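# The sharp continuity threshold for nodal sets of broken conductivity equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $\operatorname{div}(a(x,u)\nabla u)=0$, where the scalar conductivity is only measurable in $u$ and has modulus of continuity $\omega$ in $x$. For $n\ge3$ and regular moduli, unique continuation holds in this class if and only if $\int_0\omega^{-2}=\infty$. Under this condition the nodal set has locally finite $\mathcal H^{n-1}$ measure, and its singular part has locally finite $\mathcal H^{n-2}$ measure. For $C^{1/2}$ coefficients the nodal bound is polynomial in the doubling index. This lowers the $C^{1,1}$ hypothesis of Kim, Lee and Shahgholian to the optimal Hölder exponent $1/2$. In the plane we obtain a linear bound for every Hölder exponent.

## 1. Introduction

Kim, Lee and Shahgholian [KLS] studied the "broken" equation
$$\operatorname{div}\big(a_+(x)\nabla u^+-a_-(x)\nabla u^-\big)=0\tag{1.1}$$
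with positive scalar coefficients $a_\pm$. We consider weak solutions $u\in H^1_{\rm loc}(\Omega)$ of the more general equation
$$\operatorname{div}\big(a(x,u)\nabla u\big)=0\tag{1.2}$$
in a connected open set $\Omega\subset\mathbb R^n$, $n\ge2$. Here $a$ is a scalar Borel function, $0<\lambda<1$, and
$$\lambda\le a\le\lambda^{-1},\qquad |a(x,s)-a(y,s)|\le\omega(|x-y|).\tag{1.3}$$
Throughout, $\omega:(0,\infty)\to(0,\infty)$ is such that $\omega(s)/s$ is nonincreasing and $\omega(s)/s^\alpha$ is nondecreasing for some fixed $\alpha\in(0,1]$. We write
$$Z(u)=\{u=0\},\qquad S(u)=\{x:u(y)=o(|y-x|)\text{ as }y\to x\},\qquad m(x,r)=\sup_{B_r(x)}|u|.$$

### Previous results

**Broken equations.** For Hölder $a_\pm$, [KLS, Theorem 2.2(i)] stratifies $S(u)$ and gives $\dim_{\mathcal H}S(u)\le n-2$, assuming that all vanishing orders are finite. Theorem 2.2(ii) of [KLS] bounds $\mathcal H^{n-1}(Z(u))$ when $a_\pm\in C^{1,1}$. Kim [K] treated proportional matrix coefficients that are Dini continuous, but his measure estimate assumes a bound on the vanishing order.

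**Unique continuation for linear equations.** For matrix coefficients, the examples of Pliś [P], Miller [Mi] and Mandache [Ma], together with a theorem of Jeznach [J], show that the threshold is essentially $\int_0\omega^{-1}=\infty$. These examples are anisotropic, and [J, §1.1] records that no counterexample with a scalar Hölder coefficient was known. The recent preprint [B] proves strong unique continuation for linear scalar conductivities of class $C^{1/2}$.

**Measure estimates for linear equations.** Logunov's method [L] gives a nodal bound polynomial in the doubling index for Lipschitz coefficients. Naber and Valtorta [NV] bounded singular sets in that class. Under a doubling assumption, nodal or singular set bounds for Hölder and Dini coefficients are proved in [HS], [HJ] and [JW].

### New results

We use the growth condition
$$0<\sup_{B_2}|u|\le2^N\sup_{B_1}|u|,\qquad N\ge1,\tag{G}$$
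and the uniform doubling condition, with $\Lambda\ge1$,
$$0<m(x,2r)\le2^\Lambda m(x,r)\qquad(x\in\overline B_1,\ 0<r\le\tfrac12).\tag{D}$$

**Theorem A (sharp criterion).**

1. *Suppose $\int_0^1\omega(s)^{-2}ds=\infty$. A solution of (1.2)–(1.3) that vanishes to infinite order at a point vanishes identically. For solutions in $B_2$, (G) implies (D) with $\Lambda=\Lambda(n,\lambda,\omega,N)$. If $\omega(s)=Ls^{1/2}$, then $\Lambda\le C(n,\lambda,L)N$.*
2. *Suppose $\int_0^1\omega(s)^{-2}ds<\infty$ and $n\ge3$. There are a scalar coefficient $a=a(x)$ satisfying (1.3) in $B_2$ and a solution $u\in C^1(\overline B_2)$ that vanishes on $\{x_n\ge0\}$ but not identically in $B_1$.*

For example, if $n\ge3$ and $\omega(s)=s^{1/2}(\log\frac1s)^p$ near $0$, unique continuation holds exactly when $p\le1/2$.

**Theorem B (nodal and singular sets).** *For any $\omega$ as above, a solution of (1.2)–(1.3) in $B_2$ with property (D) satisfies*
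$$\mathcal H^{n-1}(Z(u)\cap B_1)\le C\Lambda^\beta,\qquad \mathcal H^{n-2}(S(u)\cap B_1)\le C',$$
*where $C=C(n,\lambda,\omega)$, $\beta=\beta(n,\lambda,\alpha)$ and $C'=C'(n,\lambda,\omega,\Lambda)$.*

**Theorem C (the plane).** *If $n=2$, then for any $\omega$ as above, (G) implies $\mathcal H^1(Z(u)\cap B_1)\le C(\lambda,\omega)N$.*

Theorems A and B give the following improvement of [KLS, Theorem 2.2].

**Corollary.** *Let $a_\pm\in C^{1/2}(\overline B_2)$ be positive, and let $u$ solve (1.1) and satisfy (G). Then all vanishing orders of $u$ are finite, so the stratification of [KLS] holds unconditionally, and*
$$\mathcal H^{n-1}(Z(u)\cap B_1)\le CN^\beta,\qquad\mathcal H^{n-2}(S(u)\cap B_1)\le C(N).$$
*For $n\ge3$, finiteness of the vanishing order and both bounds fail for some $a_+=a_-\in\bigcap_{\alpha<1/2}C^\alpha$.*

The theorems also cover bounded solutions for the conductivities $a(x)+b(x)(u^+)^s$ of [KLS, Theorem 3.3], now with $a,b\in C^{1/2}$. To our knowledge, the counterexample, unique continuation beyond $C^{1/2}$, and the polynomial bound for Hölder coefficients are new even for linear scalar equations.

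For $n\ge3$ we do not obtain linear dependence on $N$. The $C^{1,1}$ bound in [KLS] is stated as linear in the frequency, but that step is quoted from the linear theory, where we know of no such bound at that regularity. For general smooth coefficients it would be a local form of Yau's conjectured upper bound, to which counterexamples have been announced [O].

### Sources of the methods

Convexified logarithmic Carleman weights are used as in Koch–Tataru [KT]. Smoothing the coefficient at the wavelength scale also appears in [J] and [B]. The counterexample follows the mode-switching scheme of [P], [Mi] and Meshkov [Me]; the new point is to realize it with a scalar conductivity. Section 4 adapts the cone-splitting method of [NV], [HJ] and [JW]. Section 5 follows the recursion of [L], with a compactness argument in place of the simplex and hyperplane lemmas.

### Conventions

A solution of (1.2) solves a linear equation with a bounded measurable coefficient. We therefore freely use the maximum principle, Caccioppoli's inequality, local boundedness and De Giorgi's estimate [GT, Chapter 8].

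Put $\Phi_y(s)=\int_0^sa(y,\sigma)\,d\sigma$. Since $\nabla u=0$ a.e. on the preimage of a null set, for each fixed $y$ we have
$$\nabla\Phi_y(u)=a(y,u)\nabla u,\qquad\lambda|u|\le|\Phi_y(u)|\le\lambda^{-1}|u|.$$
Also $|\Phi_x(s)-\Phi_y(s)|\le\omega(|x-y|)|s|$. We write
$$\operatorname{osc}_\Omega a=\sup\{|a(x,s)-a(y,s)|:x,y\in\Omega,\ s\in\mathbb R\}.$$
Auxiliary notation is local to each section, and $\mathbb N=\{1,2,\dots\}$.

## 2. Doubling: proof of Theorem A(1)

Put $t=-\log|x|$ and regard functions of $t$ as radial functions. Let $h$ be a convex $C^2$ function on an open interval $I$, with $\tau:=h'\ge1$. Set
$$\gamma=\tau'+\operatorname{dist}(\tau,\mathbb Z)^2,\qquad\varepsilon=\min\{1,\sqrt\gamma/\tau\},\qquad\|f\|_h^2=\int e^{2h}|f|^2|x|^{-n}dx.$$

**Lemma 2.1.** *Let $z\in H^1$ and $F,g\in L^2$ have compact support in $\{t\in I\}$, and suppose $\Delta z=\operatorname{div}F+g$. Then*
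$$\big\|\varepsilon(\tau|z|+|x||\nabla z|)\big\|_h\le C_n\big(\||x|F\|_h+\||x|^2g\|_h\big).$$

*Proof.* Call the last bracket $A$. Write $x=e^{-t}\theta$, and let $f_0$ and $f_1$ be the radial and tangential parts of $|x|F$. The equation becomes
$$(\partial_t^2-(n-2)\partial_t+\Delta_\theta)z=-(\partial_t-n+2)f_0+\operatorname{div}_\theta f_1+|x|^2g.$$
Expand
$$v=e^hz,\qquad p=e^hf_0,\qquad q=e^h(\operatorname{div}_\theta f_1+|x|^2g)$$
in orthonormal spherical harmonics $Y$, of degree $k=k(Y)$. Since $\operatorname{div}_\theta:L^2\to H^{-1}$ is bounded,
$$\sum_Y\big(\|p_Y\|_2^2+(1+k)^{-2}\|q_Y\|_2^2\big)\le CA^2.$$

On degree $k$, the operator on the left factors as $(\partial_t-k-n+2)(\partial_t+k)$. Hence $G=v_Y'+(k-\tau)v_Y+p_Y$ satisfies
$$G'-(\tau+k+n-2)G=q_Y-kp_Y.$$
Multiplying by $G$ and integrating gives $(1+k)\|G\|_2\le\|q_Y\|_2+k\|p_Y\|_2$. An integration by parts now yields
$$\sum_Y\int|v_Y'|^2+\big(\tau'+(k-\tau)^2\big)v_Y^2\,dt=\sum_Y\|v_Y'+(k-\tau)v_Y\|_2^2\le CA^2.$$
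The lemma follows from $\varepsilon^2(\tau^2+k^2)\le5(\tau'+(k-\tau)^2)$ and $e^{2h}|x|^2|\nabla z|^2=|v_t-\tau v|^2+|\nabla_\theta v|^2$. ∎

**Lemma 2.2.** *There are positive constants $\eta,K,C$ depending on $n,\lambda$, and $T_0=T_0(n,\lambda,\omega)$, such that solutions of (1.2) satisfy*
$$\|\min\{1,\sqrt\gamma\}\,\zeta u\|_h\le C\big\||x||\nabla\zeta|\,(|u|+|x||\nabla u|)\big\|_h\tag{2.1}$$
*in each of the following cases.*

*(a) $\tau\in\mathbb N+\frac12$ is constant, $\operatorname{osc}_\Omega a\le\eta/\tau$, and $\zeta\in C_c^\infty(\Omega\setminus\{0\})$. No continuity of $a$ is needed here.*

*(b) $\Omega=B_1$, $\zeta\in C_c^\infty(B_{4/5}\setminus\{0\})$, and on $I=(0,\infty)$*
$$\tau\ge T_0,\qquad\tau'=K\tau^2\omega(1/\tau)^2e^{-2\alpha t}.\tag{2.2}$$

*Proof.* Let $J=a(x,u)\nabla u$. Suppose that near $\operatorname{supp}\zeta$ we have $w\in H^1$ such that $\lambda|u|\le|w|\le\lambda^{-1}|u|$ and $F=\nabla w-J$ satisfies
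$$|x||F|\le c_0\,\varepsilon\,(\tau|w|+|x||\nabla w|).\tag{2.3}$$
Then $z=\zeta w$ solves $\Delta z=\operatorname{div}(\zeta F+w\nabla\zeta)+J\cdot\nabla\zeta$, and
$$|x||\zeta F|\le c_0\varepsilon(\tau|z|+|x||\nabla z|)+c_0|x||w||\nabla\zeta|.$$
For small $c_0=c_0(n)$, the first term is absorbed in Lemma 2.1. This gives (2.1), because $\varepsilon\tau\ge\min\{1,\sqrt\gamma\}$. It remains to find $w$.

In case (a), take $w=\Phi_y(u)$ for a fixed $y\in\Omega$. Then $|F|\le\eta(\lambda\tau)^{-1}|\nabla w|$ and $\varepsilon=1/(2\tau)$, so (2.3) holds for small $\eta$.

In case (b), let $\delta(x)=|x|/\tau$. Given $K$, choose $T_0\ge5$ with $\omega(1/T_0)\le\min\{K^{-1/2},\lambda/2\}$. Then $|\nabla\delta|=1/\tau+\tau'/\tau^2\le2$, and
$$\omega(\delta)\le e^{-\alpha t}\omega(1/\tau)\le K^{-1/2}\varepsilon.$$
With a standard nonnegative mollifier $\rho$, define
$$k(x,y)=\delta(x)^{-n}\rho\Big(\frac{x-y}{\delta(x)}\Big),\qquad w(x)=\int k(x,y)\Phi_y(u(x))\,dy.$$
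We have $\int k\,dy=1$, $\int\nabla_xk\,dy=0$ and $\int|\nabla_xk|\,dy\le C/\delta$. Therefore
$$F=\Big(\int k\,[a(y,u)-a(x,u)]\,dy\Big)\nabla u+\int\nabla_xk\,[\Phi_y(u)-\Phi_x(u)]\,dy,$$
and $|F|\le\omega(\delta)(|\nabla u|+C|u|/\delta)$. Since $\lambda|\nabla u|\le|\nabla w|+|F|$, we obtain
$$|F|\le C\omega(\delta)(|\nabla w|+|w|/\delta).$$
This is (2.3) when $K=K(n,\lambda)$ is large. ∎

Assume either case of the lemma, with $u$ a bounded solution in $B_1$. Write
$$m(r)=m(0,r),\qquad H(r)=e^{h(-\log r)},\qquad\kappa(r)=\min_{r/2\le|x|\le2r}\min\{1,\sqrt\gamma\}.$$
For $0<s\le r\le1/4$, choose $\zeta=1$ on $\{s/2\le|x|\le1/2\}$, supported in $\{s/4\le|x|\le3/4\}$, with $|x||\nabla\zeta|\le C$. Use Caccioppoli's inequality on the right of (2.1), and local boundedness and the maximum principle on the left. This gives
$$\kappa(r)H(2r)m(r)\le C_1\big[H(s/4)m(s)+H(1/2)m(1)\big].\tag{2.4}$$

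Suppose that for some $\rho\le1/4$,
$$2C_1H(1/2)m(1)\le\kappa(\rho)H(2\rho)m(\rho).\tag{2.5}$$
Then (2.4) with $r=\rho$ shows that $H(1/2)m(1)\le H(s/4)m(s)$ for $s\le\rho$. Consequently
$$\kappa(r)H(2r)m(r)\le2C_1H(s/4)m(s)\qquad(s\le\rho,\ s\le r\le\tfrac14).\tag{2.6}$$

**Lemma 2.3.** *Let $\tau\in\mathbb N+\frac12$ with $\tau\ge\tau_0(n,\lambda)$, and let $\operatorname{osc}_{B_R(x)}a\le\eta/\tau$. If $m(x,R)\le(\frac R{8\rho})^\tau m(x,\rho)$ for some $\rho\le R/8$, then*
$$m(x,r)\le(16r/s)^\tau m(x,s)\qquad(0<s\le r\le\rho).$$

*Proof.* Rescale to $B_1$ and use case (a), where $H(r)=r^{-\tau}$ and $\kappa=1/2$. If $2^\tau\ge4C_1$, the hypothesis gives (2.5), and (2.6) gives the conclusion. ∎

**Proposition 2.4.** *Assume $\int_0^1\omega^{-2}=\infty$. Let $u$ be a solution in $B_R(x)$, $R\le1$, with $m(x,R)\le2^Nm(x,R/8)$ and $N\ge1$. Then*
$$m(x,2r)\le2^{\Psi(N)}m(x,r)\qquad(r\le R/2).$$
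*The function $\Psi$ depends only on $n,\lambda,\omega$, and $\Psi(N)\le CN$ if $\omega(s)=Ls^{1/2}$.*

*Proof.* Rescale to $B_1$, which preserves (1.3). Let $T=N+C_2$, with $C_2\ge T_0$ chosen below. Let $M$ be the least element of $\mathbb N+\frac12$ such that
$$\int_{1/M}^{1/T}\omega^{-2}\ge\frac K{2\alpha}.$$
It exists because the integral diverges at $0$, and $M\le CT$ when $\omega(s)=Ls^{1/2}$. Define $\tau(t)$ by
$$\int_{1/M}^{1/\tau(t)}\omega^{-2}=\frac K{2\alpha}e^{-2\alpha t}.$$
Then (2.2) holds, $T\le\tau\le M$, and $\tau\to M$ as $t\to\infty$.

Since $\omega(1)\le\tau\omega(1/\tau)\le M\omega(1)$, we have
$$ce^{-2\alpha t}\le\tau'\le CM^2e^{-2\alpha t}.$$
In particular $\kappa(1/8)\ge c$, independently of $T$. Moreover $\gamma\ge cM^{-2}$ everywhere. Indeed, if $M-\tau(t)\le1/4$ then $\gamma\ge1/16$. Otherwise $1/4<\int_t^\infty\tau'\le CM^2\tau'(t)$.

We also have $2^T\le H(r/2)/H(r)\le2^M$. So (2.5) holds with $\rho=1/8$ if $C_2$ is large. Now (2.6) gives $m(2s)\le CM16^Mm(s)$ for $s\le1/8$. Larger radii are covered by the hypothesis, so we may take $\Psi(N)=CM$. ∎

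*Proof of Theorem A(1).* Suppose $u$ vanishes to infinite order at $x$, and $\overline B_R(x)\subset\Omega$ with $R\le1$. Proposition 2.4 forces $u=0$ in $B_{R/8}(x)$. Thus the set of zeros of infinite order is open and closed in $\Omega$, which proves unique continuation.

Now assume (G), and let $x_0$ maximize $|u|$ on $\overline B_1$. Put $N_0=N$ and $N_{i+1}=N_i+\Psi(N_i)$. We claim that
$$\sup_{B_2}|u|\le2^{N_i}m(x,1/8)\qquad(x\in\overline B_1,\ |x-x_0|\le i/16).$$
This is clear for $i=0$. The induction step follows from Proposition 2.4 in $B_1(x)$, since $B_{1/16}(x)\subset B_{1/8}(y)$ when $|y-x|\le1/16$. A final application gives (D) with $\Lambda=\Psi(N_{32})$. ∎

## 3. The counterexample: proof of Theorem A(2)

We use coordinates $(x,y,t)\in\mathbb R^3$. The basic step raises the decay rate from $1$ to $1+\epsilon$ over a distance of order $1/\epsilon$, with a conductivity $e^{2\phi}=1+O(\epsilon)$ and a very small error.

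**Lemma 3.1.** *For small $\epsilon>0$ and $\kappa=1+\epsilon$, there are smooth real functions $w,\phi,\mathcal E$ on $\mathbb R^3$ such that*
$$\Delta w=(\Delta\phi+|\nabla\phi|^2+\mathcal E)\,w,\tag{3.1}$$
$$|\phi|+|\nabla\phi|\le C\epsilon,\qquad|\mathcal E|\le C\epsilon^9,\qquad|w|+|\nabla w|\le Ce^{-t},$$
*with an absolute constant $C$. Moreover $\phi=\mathcal E=0$ for $|t|\ge2/\epsilon$, and*
$$w=e^{-t}\cos x\quad(t\le-2/\epsilon),\qquad w=e^{-\kappa t}\cos\kappa y\quad(t\ge2/\epsilon).$$

*Proof.* Put $T=\epsilon t$, $\theta=\kappa y$ and $\mathbb T=\mathbb R/2\pi\mathbb Z$. Let $\mathcal O_j$ be the class of $\epsilon$-dependent smooth functions of $(x,\theta,T)\in\mathbb T^2\times\mathbb R$ that vanish for $|T|\ge2$ and are $O(\epsilon^j)$ in every $C^k$ norm in these variables. Then
$$\partial_t\mathcal O_j\subset\mathcal O_{j+1},\qquad\mathcal O_i\mathcal O_j\subset\mathcal O_{i+j}.$$
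The operators $\nabla,\Delta$ refer to $(x,y,t)$, and $\nabla',\Delta'$ refer to $(x,y)$.

*Step 1: an approximate solution.* Fix $\chi\in C_c^\infty(-2,2)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. Define
$$(P,Q)(T)=\begin{cases}(\chi e^{-2T}+1-\chi,\ \chi e^{-T}),&T\le0,\\(\chi e^{-2T},\ e^{-T}),&T\ge0.\end{cases}$$
These functions are smooth and nonnegative, and $P=Q$ only at $T=0$. Fix a smooth $\pi$-periodic function $\sigma$ with $\sigma(x)=x$ for $|x|\le1$, and set
$$W=P(T)\cos\big(x+2\epsilon\chi(T)\sigma(x)\big)+Q(T)\cos\theta.$$

Let $\mathcal L=e^t\Delta e^{-t}=\Delta-2\partial_t+1$. Then $R:=\mathcal LW\in\mathcal O_1$. Moreover $R=0$ on
$$U=\{|T|<1,\ \operatorname{dist}(x,\pi\mathbb Z)<1\}.$$
Indeed, on the component of $U$ containing $x=j\pi$,
$$e^{-t}W=(-1)^je^{-(1+2\epsilon)t}\cos\big((1+2\epsilon)(x-j\pi)\big)+e^{-\kappa t}\cos\kappa y,$$
which is harmonic.

*Step 2: making the error divisible by the solution.* For $|T|\le2$,
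$$\Gamma:=W^2+|\nabla W|^2=P^2+Q^2+2PQ\cos x\cos\theta+O(\epsilon).$$
The main term can vanish only when $T=0$ and $x\in\pi\mathbb Z$. Hence $\Gamma\ge c>0$ on $\{|T|\le2\}\setminus U$ for small $\epsilon$. So $g=-R/(2\Gamma)$, defined to be zero on $U$, belongs to $\mathcal O_1$.

By the product rule,
$$\mathcal L(W+gW^2)=R+2g|\nabla W|^2+W\big[W\mathcal Lg+4\nabla W\cdot\nabla g+2g\Delta W-4gW_t\big].$$
Since $R+2g|\nabla W|^2=-2gW^2$, the right side is $W$ times an element of $\mathcal O_1$. Thus $w_1=e^{-t}W(1+gW)$ satisfies
$$\Delta w_1=V_1w_1,\qquad V_1\in\mathcal O_1.$$

*Step 3: converting the potential into a conductivity.* The obstruction is the mean of the potential over $\mathbb T^2$, which we remove by modifying $w_1$. For $\mu=\mu(T)\in\mathcal O_1$, put $f=\mu W^2$ and $w=e^fw_1$. Since $\nabla f$ is divisible by $W$, we have $\Delta w=V(\mu)w$ with the smooth potential
$$V(\mu)=V_1+\Delta f+|\nabla f|^2-2f_t+2\nabla f\cdot\nabla\log(1+gW)+4\mu|\nabla W|^2+2\mu_tWW_t.$$

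For $\phi\in\mathcal O_1$, define $\mathcal E(\mu,\phi)=V(\mu)-\Delta\phi-|\nabla\phi|^2$, so that (3.1) holds. Initially $\mathcal E(0,0)=V_1\in\mathcal O_1$.

Let $\dot\mu(T),\dot\phi\in\mathcal O_j$ be increments. Every $t$-derivative, and every further factor from $\mathcal O_1$, gains a power of $\epsilon$. Therefore
$$\mathcal E(\mu+\dot\mu,\phi+\dot\phi)\equiv\mathcal E(\mu,\phi)+\dot\mu\,G-\Delta'\dot\phi\pmod{\mathcal O_{j+1}},$$
where $G=\Delta'(W^2)+4|\nabla'W|^2$. The mean of $G$ over $\mathbb T^2$ is
$$\langle G\rangle=2(P^2+Q^2)+O(\epsilon)\ge c>0\qquad(|T|\le2).$$

If $\mathcal E=\mathcal E(\mu,\phi)\in\mathcal O_j$, choose
$$\dot\mu=-\langle\mathcal E\rangle/\langle G\rangle,\qquad\dot\phi=(\Delta')^{-1}(\mathcal E+\dot\mu G).$$
Here $\Delta'=\partial_x^2+\kappa^2\partial_\theta^2$ is inverted on mean-zero functions on $\mathbb T^2$, for each $T$. Both increments lie in $\mathcal O_j$, and the new error lies in $\mathcal O_{j+1}$. After eight such steps, $\mathcal E\in\mathcal O_9$. The other assertions follow because $g,\mu,\phi\in\mathcal O_1$. ∎

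*Proof of Theorem A(2).* Put $\omega_0(s)=\min\{\delta\omega(s),s^{1/4}\}$, where $\delta>0$ is a small absolute constant. Then $\int_0^1\omega_0^{-2}<\infty$. Starting from a large $k_1$, define
$$\epsilon_j=\omega_0(1/k_j),\qquad k_{j+1}=(1+\epsilon_j)k_j,\qquad\ell_j=\frac6{\epsilon_jk_j}.$$
We have $k_{j+1}-k_j\ge\omega_0(1)$, so $k_j\to\infty$. Also
$$\int_{1/k_{j+1}}^{1/k_j}\omega_0^{-2}\ge\frac1{\epsilon_j(1+\epsilon_j)k_j}\ge\frac{\ell_j}{12}.$$
Thus $t_j=-\sum_{i\ge j}\ell_i$ is finite and increases to $0$. Let $c_j$ be the midpoint of $[t_j,t_{j+1}]$.

*Gluing.* On the slab $t_j\le t\le t_{j+1}$, take the functions of Lemma 3.1 with $\epsilon=\epsilon_j$, evaluated at $k_j(x,y,t-c_j)$. Interchange $x$ and $y$ when $j$ is even. Multiply $\mathcal E$ by $k_j^2$ and $w$ by $b_je^{-3/\epsilon_j}$, where
$$b_1=1,\qquad b_{j+1}=b_je^{-6/\epsilon_j-3}.$$
Use the first formula also for $t<t_1$, and set $w=\phi=\mathcal E=0$ for $t\ge0$.

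Near $t=t_j$, the two adjacent definitions of $w$ both equal $b_je^{-k_j(t-t_j)}$ times the same cosine. Hence (3.1) holds smoothly for $t<0$. On the $j$th slab,
$$|\mathcal E|\le Ck_j^2\epsilon_j^9\le C\epsilon_1,\qquad|w|+|\nabla w|+|w\nabla\phi|\le Ck_jb_j\to0.$$

The part $\phi_j$ of $\phi$ supported in this slab satisfies
$$|\phi_j(p)-\phi_j(q)|\le C\omega_0(1/k_j)\min\{1,k_j|p-q|\}\le C\omega_0(|p-q|).$$
The supports are disjoint, so $\phi$ has modulus of continuity $C\omega_0$, with $C$ absolute.

Regard these functions as defined on $\mathbb R^n$, with $t=x_n$. The function $u_0=e^{-\phi}w$ is $C^1$, and (3.1) gives
$$\operatorname{div}(e^{2\phi}\nabla u_0)=\mathcal Ee^{2\phi}u_0.\tag{3.2}$$
This holds weakly across $t=0$ because the flux is continuous.

*Removing the error.* For large $k_1$, the Dirichlet problem for (3.2) in $B_3$ is coercive. Let $\psi$ be its solution with boundary value $1$. The energy estimate and interior Schauder estimates [GT, §8.11] give $\|\psi-1\|_{C^1(\overline B_2)}\le C\epsilon_1$, with $C$ independent of $k_1$. Set
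$$a=e^{2\phi}\psi^2,\qquad u=u_0/\psi.$$
Then $a\nabla u=e^{2\phi}(\psi\nabla u_0-u_0\nabla\psi)$ is divergence free. The function $u$ vanishes for $x_n\ge0$, but not identically in any neighbourhood of the origin.

Finally, $|a-1|\le C\epsilon_1$, and on $B_2$
$$|a(p)-a(q)|\le C_0\delta\,\omega(|p-q|)+C\epsilon_1|p-q|,$$
with $C_0$ absolute. Take $\delta=1/(2C_0)$ and then $k_1$ large. Since $\omega(s)\ge s\,\omega(4)/4$ for $s\le4$, this gives (1.3). ∎

## 4. Measure estimates for bounded doubling

**Proposition 4.1.** *Let $u$ solve (1.2)–(1.3), and let $E\subset Z(u)$ have diameter at most $R\le1$. Suppose that for every $x\in E$ we have $B_{2R}(x)\subset\Omega$ and*
$$0<m(x,2r)\le2^\Lambda m(x,r)\qquad(r\le R).$$
*Then, with $C=C(n,\lambda,\omega,\Lambda)$,*
$$\mathcal H^{n-1}(E)\le CR^{n-1},\qquad\mathcal H^{n-2}(E\cap S(u))\le CR^{n-2}.$$

*Proof.* Rescale to $R=1$. Constants may depend on $n,\lambda,\omega,\Lambda$. Write $S=S(u)$, and let $\|\cdot\|$ be the $L^2(B_1)$ norm. For $x\in E$ put
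$$v_{x,r}(\xi)=\Phi_x(u(x+r\xi)),\qquad\hat v_{x,r}=\frac{v_{x,r}}{\|v_{x,r}\|},\qquad D(x,r)=\log_2\frac{\|v_{x,2r}\|}{\|v_{x,r}\|}.$$
Local boundedness and doubling give $\|v_{x,r}\|\asymp m(x,r)$ and $D\le C$.

The function $v_{x,r}$ solves $\operatorname{div}(b\nabla v)=0$ with $|b(\xi)-1|\le C(r|\xi|)^\alpha$. Consider any sequence of coefficients, solutions and points with $r\to0$. A subsequence of $\hat v_{x,r}$ converges locally uniformly to a harmonic polynomial $p$ with $p(0)=0$ and $\|p\|=1$. If also $y\in E$ and $(y-x)/r\to e$, then $\hat v_{y,r}$ converges to a positive multiple of $p(\cdot+e)$, because $\Phi_y/\Phi_x\to1$ uniformly.

By orthogonality, $\|p(s\,\cdot)\|^2=\sum c_ks^{2k}$ with $c_k\ge0$. So the corresponding index $D_p(s)$ increases from the lowest to the highest degree present in $p$. It is strictly increasing unless $p$ is homogeneous.

*Step 1: the index cannot return above a half-integer.* There is $r_0\in(0,1/4]$ such that for $x\in E$, $r\le r_0$ and $d\in\mathbb N$, we have $D(x,r)>1/2$ and
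$$D(x,r)\le d-\tfrac12\ \Longrightarrow\ D(y,s)\le d-\tfrac12\qquad(y\in E,\ |y-x|\le r_0r,\ s\le r/2).\tag{4.1}$$
The first assertion follows from $D_p\ge1$. If (4.1) failed with $s\in[r/4,r/2]$ along a sequence $r_0\to0$, a limit would satisfy $D_p(1)\le d-\frac12\le D_p(s')$ for some $s'\le1/2$. Then $p$ would be homogeneous of half-integer degree, which is impossible. Smaller $s$ are reached by iterating at $y$.

Define
$$r_d(x)=\sup\{r\le r_0:D(x,r)\le d-\tfrac12\},\qquad\sup\emptyset=0.$$
Then $r_1\equiv0$, and $r_d\equiv r_0$ for $d\ge d_*$, where $d_*\le C$. By (4.1),
$$d-\tfrac12<D(x,s)\le d+\tfrac12\qquad\text{if }r_d(x)<s<r_{d+1}(x)/2,\tag{4.2}$$
$$r_d(y)\ge r_d(x)/2\qquad\text{if }y\in E,\ |y-x|<r_0r_d(x).\tag{4.3}$$

*Step 2: one polynomial on each range of scales.* Let $\mathcal P_d$ be the set of homogeneous harmonic polynomials of degree $d$ and norm $1$. For large $K$ and $d<d_*$, let
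$$I_d(x)=\{r>0:Kr_d(x)\le r\le r_{d+1}(x)/K\}.$$
We write $o(1)$ for quantities that tend to zero uniformly as $K\to\infty$. We claim that there is $P_x\in\mathcal P_d$ with
$$\|\hat v_{x,r}-P_x\|=o(1)\qquad\text{for all }r\in I_d(x).\tag{4.4}$$

Compactness and (4.2) give this with a polynomial that may depend on $r$. To remove that dependence, let $\Pi$ be the orthogonal projection onto the span of $\mathcal P_d$, and put $Q(r)=r^{-d}\Pi v_{x,r}$. By the energy and Caccioppoli inequalities, the harmonic replacement $f$ of $v_{x,r}$ in $B_1$ satisfies
$$\|v_{x,r}-f\|\le Cr^\alpha\|v_{x,r}\|.$$
The polynomial $s^{-d}\Pi(f(s\,\cdot))$ does not depend on $s\le1$. Since $\|\Pi\hat v_{x,r}\|\ge1/2$ on $I_d(x)$, we obtain
$$\|Q(sr)-Q(r)\|\le Cr^\alpha\|Q(r)\|\qquad(r\in I_d(x),\ \tfrac12\le s\le1).$$
Summing over dyadic scales shows that $Q$ is constant on $I_d(x)$ up to a relative error $CK^{-\alpha}$. This proves (4.4).

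For $d=1$, the same estimate shows that $r_2(x)>0$ implies $\liminf_{r\to0}m(x,r)/r>0$. Thus
$$r_2=0\quad\text{on }E\cap S.\tag{4.5}$$

*Step 3: cone splitting.* Let $x,y\in E$, $r=|x-y|\in I_d(x)$ and $e=(y-x)/r$. Then
$$\|\partial_eP_x\|=o(1)\ \text{ if }r\in I_d(y),\qquad|\nabla P_x(e)|=o(1)\ \text{ if }y\in S.\tag{4.6}$$
To see this, pass to a limit as $K\to\infty$, with $P_x\to P$. In the first case $P(\cdot+e)$ is homogeneous of degree $d$, so its part $\partial_eP$ of degree $d-1$ vanishes. In the second case (4.5) shows that $P(\cdot+e)$ has index at least $3/2$ at all scales, so $\nabla P(e)=0$.

For $P\in\mathcal P_d$, let $\pi_P$ be the orthogonal projection onto $V_P=\{e:\partial_eP=0\}$. If $d=1$, then $\dim V_P=n-1$. If $d\ge2$, then $\dim V_P\le n-2$. When $\dim V_P=n-2$, the polynomial $P$ is a homogeneous harmonic polynomial of two variables, so $\nabla P\ne0$ off $V_P$.

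Hence each $P$ has a neighbourhood $U_P$ with the following property. For $P'\in U_P$ and unit vectors $e$ with $|\pi_Pe|\le1/2$, the norm $\|\partial_eP'\|$ is bounded below. So is $|\nabla P'(e)|$ when $\dim V_P=n-2$. Cover each $\mathcal P_d$, $d<d_*$, by finitely many $U_P$. Then fix $K$ so that the errors in (4.6) are smaller than all these lower bounds.

*Step 4: induction on $d$.* We prove the following statement.

> $(*_d)$ If $G\subset E$, $\operatorname{diam}G\le\rho$ and $r_d\ge\rho>0$ on $G$, then $\mathcal H^{n-1}(G)\le C\rho^{n-1}$ and $\mathcal H^{n-2}(G\cap S)\le C\rho^{n-2}$.

For $d=1$ the set $G$ is empty, and $(*_{d_*})$ implies the proposition. Assume $(*_d)$, and suppose $r_{d+1}\ge\rho$ on $G$.

Points with $r_d\ge\rho/K^2$ are handled by $(*_d)$. After splitting the rest into boundedly many pieces, we may assume that $\operatorname{diam}G\le\rho/K$ and that all $P_x$, $x\in G$, lie in one $U_P$. Write $\pi=\pi_P$ and $\ell=\dim V_P$. By Step 3,
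$$|x-y|\le\max\{2|\pi(x-y)|,Kr_d(x),Kr_d(y)\}\qquad(x,y\in G).\tag{4.7}$$
If $\ell=n-2$, then also
$$|x-y|\le\max\big\{2|\pi(x-y)|,K\min\{r_d(x),r_d(y)\}\big\}\qquad(x,y\in G\cap S).\tag{4.8}$$

Let $(G',k)$ be $(G,n-1)$ or $(G\cap S,n-2)$. In the second case we may assume $d\ge2$, by (4.5). Thus $\ell\le k$. By (4.7), the set $G'\cap\{r_d=0\}$ is a Lipschitz graph over a subset of $V_P$, so its $\mathcal H^k$ measure is at most $C\rho^k$. This settles $d=1$. For $d\ge2$ it remains to treat the points with $r_d>0$.

Suppose first that $\ell<k$. By (4.7), the set $G'\cap\{2^{-j}\rho\le r_d<2^{1-j}\rho\}$ splits into $C2^{j\ell}$ sets of diameter at most $2^{-j}\rho$. By $(*_d)$, the total measure is at most
$$C\sum_{j\ge1}2^{j\ell}(2^{-j}\rho)^k\le C\rho^k.$$

Suppose finally that $\ell=k=n-2$. Vitali's lemma gives disjoint balls $B_{s_i}(x_i)$, with $x_i\in G'$ and $s_i=r_0r_d(x_i)/5$, whose fivefold dilates cover $G'\cap\{r_d>0\}$. By (4.3) and $(*_d)$, each dilate contributes at most $Cs_i^{n-2}$.

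If the balls $B_{s_i/4}(\pi x_i)$ and $B_{s_j/4}(\pi x_j)$ in $V_P$ meet and $i\neq j$, then $2|\pi(x_i-x_j)|<|x_i-x_j|$. So (4.8) gives
$$s_i+s_j\le|x_i-x_j|\le C\min\{s_i,s_j\}.$$
Since the original balls are disjoint, these balls in $V_P$ have bounded overlap. Hence $\sum s_i^{n-2}\le C\rho^{n-2}$, which proves $(*_{d+1})$. ∎

Proposition 4.1 gives the singular set estimate in Theorem B.

## 5. The polynomial nodal bound

For $N\ge1$, let $R_N(x)$ be the supremum of the radii $R$ such that $B_R(x)\subset\Omega$ and
$$0<m(x,r)\le(16r/s)^Nm(x,s)\qquad(0<s\le r\le R).$$
Set $R_N(x)=0$ if there is no such radius. The function $R_N(x)$ is nondecreasing in $N$.

**Lemma 5.1.** *There is $K=K(n,\lambda)\ge2$ with the following property. Let $u$ solve (1.2), with $\lambda\le a\le\lambda^{-1}$, $\operatorname{osc}_\Omega a\le N^{-2}$ and $N\ge K$. Suppose $\operatorname{diam}E\le d$ and*
$$R_N\ge Kd,\qquad R_{(1-1/K)N}<d/K\qquad\text{on }E.$$
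*Then $E$ is covered by finitely many balls whose diameters satisfy $\sum d_i^{n-1}\le\frac12d^{n-1}$.*

*Proof.* Suppose the statement fails for $K=j$, $j=2,3,\dots$, with data $u_j,N_j,E_j$. After scaling and translating, $d=1$ and $0\in E_j$. Along a subsequence, $\overline E_j$ converges in Hausdorff distance to a compact set $X$. It suffices to prove $\mathcal H^{n-1}(X)=0$, since a finite open cover of $X$ also covers $E_j$ for large $j$.

*Step 1: a logarithmic limit.* Put
$$\varphi_j=N_j^{-1}\log\frac{|u_j|}{\sup_{B_1}|u_j|}.$$
Then $\varphi_j\le\log(16r)$ on $B_r$ for $1\le r<j$. Pass to a subsequence along which $\sup_B\varphi_j$ converges in $[-\infty,\infty)$ for every open ball $B$ with rational centre and radius. Define
$$\varphi(y)=\inf_{B\ni y}\,\lim_j\,\sup_B\varphi_j.$$
This function is upper semicontinuous. We have $\limsup\varphi_j(y_j)\le\varphi(y)$ whenever $y_j\to y$. For each $y$ there is also a sequence $y_j\to y$ with $\varphi_j(y_j)\to\varphi(y)$.

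*Step 2: comparison with logarithms.* Let $D$ be bounded and open, $z\notin\overline D$, and $\sigma\ge0$. We claim that
$$\sup_D\big(\varphi-\sigma\log|\cdot-z|\big)\le\max_{\partial D}\big(\varphi-\sigma\log|\cdot-z|\big).\tag{5.1}$$
It suffices to treat $\sigma>0$. Fix $y\in D$ and a real number $b$ larger than the right side. Choose a compact neighbourhood $U$ of $\partial D$, avoiding $y$ and $z$, on which $\varphi-\sigma\log|\cdot-z|\le b$. Choose $\zeta\in C_c^\infty(D)$ equal to $1$ near $y$, with $\operatorname{supp}\nabla\zeta\subset\operatorname{int}U$.

Take $\tau_j\in\mathbb N+\frac12$ with $\tau_j/N_j\to\sigma$, and $y_j\to y$ with $\varphi_j(y_j)\to\varphi(y)$. Lemma 2.2(a), centred at $z$, applies for large $j$. On balls of radius $1/N_j$ near $\overline D$, the weight varies by a bounded factor. Using local boundedness and Caccioppoli's inequality on such balls, we get
$$|y_j-z|^{-\tau_j}|u_j(y_j)|\le CN_j^{1+n/2}\sup_U\big(|\cdot-z|^{-\tau_j}|u_j|\big).$$
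Take logarithms, divide by $N_j$, and let $j\to\infty$. This gives $\varphi(y)-\sigma\log|y-z|\le b$, which proves (5.1).

*Step 3: exact growth at points of $X$.* Let $x\in X$, and take $x_j\in E_j$ with $x_j\to x$. Put
$$M(r)=\max_{\overline B_r(x)}\varphi,\qquad M_j(r)=\sup_{B_r(x_j)}\varphi_j.$$
For $r'<r$, Step 1 gives
$$M(r')\le\liminf M_j(r)\le\limsup M_j(r)\le M(r).$$
We have $M_j(2)\ge0$, and $M_j(r)-M_j(s)\le\log(16r/s)$ for $s\le r<j$. Thus $M$ is finite.

By (5.1) on balls and annuli, $M(r)=\max_{\partial B_r(x)}\varphi$, and $M$ is convex in $\log r$. In particular $M$ is continuous and $M_j\to M$. Letting $r\to\infty$ in $M(r)-M(s)\le\log(16r/s)$ shows that all slopes of $M$, as a function of $\log r$, are at most $1$.

Suppose some slope is less than $1$. By convexity there are $\sigma\in(0,1)$, $R>0$ and a small $\rho<R/8$ with
$$M(R)-M(\rho)<\sigma\log\frac R{8\rho}.$$
Apply Lemma 2.3 with $\tau_j/N_j\to\sigma$. For large $j$ it gives
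$$R_{(1-1/j)N_j}(x_j)\ge R_{\tau_j}(x_j)\ge\rho>1/j,$$
contrary to hypothesis. Therefore $M(r)=\log r+\mu$ for all $r>0$.

Letting $r\to\infty$ shows that $\mu$ does not depend on $x\in X$. After subtracting $\mu$ from $\varphi$, we have
$$\max_{\partial B_r(x)}e^\varphi=r\quad(x\in X,\ r>0),\qquad e^{\varphi(y)}\le\operatorname{dist}(y,X)\quad(y\in\mathbb R^n).\tag{5.2}$$

*Step 4: $X$ is $\mathcal H^{n-1}$-null.* By (5.2), for each $x\in X$ and $r>0$ there is an open ball of radius $r$ that misses $X$ and has $x$ on its boundary. Letting $r\to\infty$ gives a supporting hyperplane at $x$. So $X$ lies in the boundary of its convex hull, and hence in finitely many Lipschitz graphs.

Suppose $\mathcal H^{n-1}(X)>0$. By Rademacher's theorem and the Lebesgue density theorem, we can choose coordinates so that $0\in X$ and
$$\operatorname{dist}(y,X)=o(|y|)\qquad\text{as }y\to0\text{ in }\{y_n=0\}.$$
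Fix $r$ so small that $\operatorname{dist}(y,X)\le r/5$ on $\{y_n=0\}\cap\overline B_{5r}$.

Apply (5.1) with $D=B_{5r}\cap\{y_n>0\}$, $z=-re_n$ and $\sigma=2$. By (5.2), on both the flat and the curved part of $\partial D$ we have
$$e^{\varphi(y)}|y-z|^{-2}\le\frac1{5r}.$$
Hence $e^\varphi\le4r/5$ on the upper half of $\overline B_r$. The same argument applies to the lower half. This contradicts (5.2). ∎

*Proof of the nodal bound in Theorem B.* For $N\ge1$, let $\mathcal F(N)$ be the supremum of $\mathcal H^{n-1}(E)/d^{n-1}$ over the following data:

- solutions of (1.2)–(1.3) in any domain $\Omega$ with $\operatorname{osc}_\Omega a\le N^{-2}$;
- numbers $0<d\le1$ and sets $E\subset Z(u)$ with $\operatorname{diam}E\le d$ and $R_N\ge Kd$ on $E$.

By Proposition 4.1, $\mathcal F$ is bounded on bounded intervals.

Let $N\ge K$. The part of $E$ where $R_{(1-1/K)N}\ge d/K$ splits into $C(n,K)$ sets of diameter at most $d/K^2$. Lemma 5.1 covers the rest. Hence
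$$\mathcal F(N)\le C(n,K)\,\mathcal F\big((1-1/K)N\big)+\tfrac12\mathcal F(N).$$
Absorbing the last term and iterating gives $\mathcal F(N)\le CN^{\beta_0}$, with $\beta_0=\beta_0(n,\lambda)$.

Now assume (D). Then $m(x,r)\le(2r/s)^\Lambda m(x,s)$ for $x\in\overline B_1$ and $s\le r\le1$. Split $Z(u)\cap B_1$ into $Cd^{-n}$ sets $E$ of diameter at most $d=c\Lambda^{-2/\alpha}$. For each one, restrict $u$ to a ball of radius $(K+1)d$ centred at a point of $E$. If $c$ is small, then $\operatorname{osc}a\le\Lambda^{-2}$ on that ball, and $R_\Lambda\ge Kd$ on $E$. Therefore
$$\mathcal H^{n-1}(Z(u)\cap B_1)\le Cd^{-1}\mathcal F(\Lambda)\le C\Lambda^{\beta_0+2/\alpha}.\qquad∎$$

## 6. The plane: proof of Theorem C

We use the following standard facts [AIM, Chapters 3, 5 and 16], with constants depending only on $\lambda$. A solution of $\operatorname{div}(b\nabla u)=0$ in $B_2\subset\mathbb C$, with $\lambda\le b\le\lambda^{-1}$ measurable, has the form
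$$u=(\operatorname{Re}F)\circ\chi.$$
Here $F$ is holomorphic and $\chi$ is a quasiconformal self-map of $B_2$ fixing $0$. The maps $\chi^{\pm1}$ are quasisymmetric, and $\chi(B_1)\subset B_\rho$ for some $\rho<2$. Moreover $\|\nabla\chi^{-1}\|_{L^p(B_2)}\le C$ for some $p>2$.

We may assume that $u$ has a zero in $B_1$. Fix $\rho<\rho_1<\rho_2<\rho_3<2$. Then $\sup_{B_1}|u|\le4\sup_{B_\rho}|F'|$, so (G) gives
$$\sup_{B_{\rho_3}}|F'|\le C2^N\sup_{B_\rho}|F'|.$$
By Jensen's formula, $F'$ has at most $CN$ zeros $z_j$ in $B_{\rho_2}$, counted with multiplicity. Divide $F'$ by their Blaschke product in $B_{\rho_2}$, obtaining a zero-free function $g$. Harnack's inequality for $\log(\sup_{B_{\rho_2}}|g|/|g|)$ gives $|g'/g|\le CN$ in $B_{\rho_1}$. Consequently
$$\Big|\frac{F''}{F'}(z)\Big|\le\frac1{\delta(z)}:=C_1N+\sum_j\frac1{|z-z_j|}\qquad(z\in B_{\rho_1}).$$
We take $C_1\ge1/(\rho_1-\rho)$. The function $\delta$ is $1$-Lipschitz. Since the conjugate exponent $p'$ is less than $2$, we have $\|1/\delta\|_{L^{p'}(B_2)}\le CN$.

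Let $z\in\chi(Z(u)\cap B_1)\setminus\{z_j\}$. On $B_{\delta(z)/4}(z)$ we have $|F'/F'(z)-1|\le e^{1/3}-1<1/2$. Hence
$$\sup_{B_s(z)}|\operatorname{Re}F|\asymp s|F'(z)|\qquad(s\le\delta(z)/4).\tag{6.1}$$
Cover the set of these points by discs $D_i=B_{\delta(\zeta_i)/4}(\zeta_i)$, centred in the set, such that the discs $\frac15D_i$ are disjoint. Put $d_i=\operatorname{diam}\chi^{-1}(D_i)$.

By (6.1) and quasisymmetry, $0<m(x,2r)\le Cm(x,r)$ for $x\in Z(u)\cap B_1\cap\chi^{-1}(D_i)$ and $r\le cd_i$. By Proposition 4.1, this part of the nodal set has length at most $C(\lambda,\omega)d_i$.

Quasisymmetry also shows that every circle about $\zeta_i$ with radius between $\delta(\zeta_i)/40$ and $\delta(\zeta_i)/20$ has an image under $\chi^{-1}$ of length at least $cd_i$. Integrating over the radius gives
$$d_i\le C\int_{\frac15D_i}\frac{|\nabla\chi^{-1}|}{\delta}.$$
The finitely many points $\chi^{-1}(z_j)$ have zero length. Summing over $i$ and using Hölder's inequality,
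$$\mathcal H^1(Z(u)\cap B_1)\le C\|\nabla\chi^{-1}\|_{L^p(B_2)}\|1/\delta\|_{L^{p'}(B_2)}\le CN.\qquad∎$$

The functions $\operatorname{Re}z^N$ show that linear growth is optimal.
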